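\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\w}{\mathsf{w}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\med}{med}

\begin{document}

\title{Motion of discrete interfaces in a random medium:\\ critical scaling and effective velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We determine the limit of the Almgren--Taylor--Wang scheme, in all regimes of the time step $\tau$ and the lattice spacing $\e$, for an interface spanning a strip in a planar nearest-neighbour ferromagnet with random inclusions of fixed contrast. The medium is chosen so that its static problem is exactly solvable. In periodic media the critical scaling is $\tau\sim\e$. Here we prove that it is $\tau\sim\sqrt\e$, with no logarithmic correction. Below this scale the interface is pinned, and above it the interface follows the curvature flow of the homogenized energy. At the critical scale the limit is a deterministic, fully nonlinear curvature flow with a positive pinning threshold. After an explicit change of units, its velocity is a single function, independent of the slope and of the density of the inclusions, given by a homogenization formula in the directed landscape.
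\end{abstract}

\section{Introduction}

An interface in a spin system on $\e\Z^2$ can be set in motion by the scheme of Almgren, Taylor and Wang \cite{ATW}. Given a time step $\tau$, one requires that
\begin{equation}\label{atw}
E_{k+1}\quad\hbox{minimizes}\quad P_\e(E)+\frac1\tau D_\e(E,E_k),
\end{equation}
where $P_\e$ is the ferromagnetic energy and $D_\e$ measures the displacement. For very small $\tau$ the sets are trapped by local minima, while for large $\tau$ they only feel the $\Gamma$-limit of $P_\e$ (see \cite{Bra}). For a given medium there are then two basic problems: to find the scaling of $\tau$ that separates these behaviours, and to find the motion at that scaling.

For the homogeneous square lattice both were solved by Braides, Gelli and Novaga \cite{BGN}. The critical scaling is $\tau\sim\e$, and the velocity is a quantized function of the crystalline curvature. Braides and Scilla \cite{BS} added periodic inclusions of stronger bonds. They found the same scaling, but a different pinning threshold and a different velocity, given by a one-dimensional homogenization formula. The scaling $\tau\sim\e$ is also the one considered by Scilla \cite{Sci} and Ruf \cite{Ruf} for periodic and random perturbations whose contrast vanishes with $\e$. For homogeneous lattices in any dimension, Chambolle, De Gennaro and Morini \cite{CDM} removed the pinning by changing the distance. Forced motions in continuous time through random obstacles are studied, among others, in \cite{DDS,FI}. To our knowledge, neither the critical scaling nor the critical motion of (\ref{atw}) has been determined for any random medium of fixed contrast.

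We solve both problems for a random counterpart of the medium of \cite{BS}. All bonds have strength $\alpha=1$, except that each vertical bond of a checkerboard pattern has strength $\beta=3$ with probability $q\in(0,1)$, independently. An interface of slope $p$ then costs $1+\vp(p)$ per unit horizontal length, where
\begin{equation}\label{phi}
\vp(p)=\frac{2-q-2\sqrt{(1-q)(1-p^2)}}{q}\qquad\hbox{for } |p|<p_*:=\frac q{2-q}.
\end{equation}
We start from the subgraph of a function with Lipschitz constant less than $p_*$, keep the ends of the interface fixed, and minimize over all sets. If $\tau/\sqrt\e\to\gamma\in[0,+\infty]$, the interfaces converge in probability to the graph of a deterministic function $U(x,t)$ (Theorems \ref{main} and \ref{extreme}). For $\gamma=0$ there is no motion. For $\gamma=+\infty$ we obtain the homogenized flow $U_t=\vp''(U_x)U_{xx}$. For $0<\gamma<+\infty$, $U$ is the unique solution of
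\begin{equation}\label{law}
U_t=a(U_x)\,f\Bigl(\frac{\vp''(U_x)U_{xx}}{a(U_x)}\Bigr),\qquad
a(p)=\gamma^{-2/3}\bigl[16(1-p^2)(\vp(p)^2-p^2)\bigr]^{1/6},
\end{equation}
where possible jumps of $f$ are filled in. The {\em effective velocity} $f$ is nondecreasing, vanishes on an interval $(-F_c,F_c)$ with $F_c>0$, and satisfies $f(F)/F\to1$ at infinity. It does not depend on $q$, $p$ or $\gamma$. It is defined by running the scheme in the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, the conjectured scaling limit of planar random metrics.

The exponent has a simple heuristic explanation. One step of the scheme relaxes the interface over a length $\sqrt\tau$ and displaces it by $\tau$. Over that length a minimal interface wanders by $\e^{1/3}(\sqrt\tau)^{2/3}$ (see \cite{HH}), and the two quantities are comparable when $\tau\sim\sqrt\e$.

The main difficulty is that a velocity need not exist. The interface is rough at the scale at which it moves, so there is no reduction to a one-dimensional problem. Moreover, it selects the part of the medium that it visits, and we have no subadditive quantity or concentration estimate for the dynamics. We define $f$ through medians, so that a wrong velocity is excluded in a given box only with probability $1/2$. We then show that the discrete motion has square-integrable second differences. This makes it nearly a polynomial on long rows of boxes, and a counting argument shows that it has too little freedom to select the boxes where a wrong velocity is possible. Pinning is proved separately, by a multiscale construction of barriers.

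Our results concern this particular medium, the $\ell^1$ distance in $D_\e$, and graphs with slopes in $(-p_*,p_*)$. Closed curves are not treated. The static information that we use is deduced from known theorems on last-passage percolation, whose analogues for general independent bonds are open problems.

\bigskip
Section \ref{setting} introduces the energies and the scheme and collects the static estimates. Section \ref{graph} starts with the reduction to graphs and the bound on second differences. Pinning is proved in Subsection \ref{pinning}, the effective velocity is defined in Subsection \ref{velocity}, and the limit motions are described in Subsection \ref{limit}. Section \ref{props} gives the properties of $f$ and the pinning threshold.

\section{Setting of the problem}\label{setting}

We fix $q\in(0,1)$ and $0<p_0<p_1<p_2<p_*$. The letters $c,C$ denote positive constants independent of $\e$, and $\asymp$ denotes equality up to such constants. {\em With high probability} means with probability tending to $1$ as $\e\to0$.

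\subsection{Ferromagnetic energies with random inclusions}

For $(x,y)\in\Z^2$ let $\omega(x,y)=0$ if $x+y$ is even, and let the other $\omega(x,y)$ be independent Bernoulli variables of mean $q$. The bond between $i=(x,y)$ and $j=(x,y+1)$ has strength $c_{ij}=1+2\omega(x,y)$. Horizontal bonds have strength $1$.

A {\em path} on an integer interval $I=[x',x'']$ is a function $u:I\to\Z$. Up to terms depending only on $I$ and the end values, the energy of its subgraph is
$$
H(u)=H(u;I)=\sum_{x=x'}^{x''-1}\bigl(|u(x+1)-u(x)|+2\omega(x,u(x))\bigr).
$$
The minimum of $H$ among paths with endpoints $A,B\in\Z^2$ is denoted by $D(A,B)$, and minimizers are called {\em geodesics}. If $u,w$ are paths on $I,J$ and $u\le w$ at the ends of $I\cap J$, then
\begin{equation}\label{exch}
H(u\wedge w;I)+H(u\vee w;J)\le H(u;I)+H(w;J),
\end{equation}
where only the values in $I\cap J$ are exchanged. When $B-A=(m,pm+r)$, we write $H_p$ and $D_p$ for $H$ and $D$ minus the linear term $\vp(p)m+\vp'(p)r$.

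The symbol $Y$ stands for any nonnegative random variable with $\Eb\, e^{cY}\le C$.

\begin{prop}\label{tails}
There is $\eta_0>0$ such that, if $B-A=(m,pm+r)$ with $|p|\le p_2$ and $|r|\le\eta_0m$, then
$$
c\,r^2/m-Ym^{1/3}\le D_p(A,B)\le C\,r^2/m+Ym^{1/3}.
$$
\end{prop}

\begin{proof}
We use a variant of the correspondence with the exclusion process found in \cite{BEG}; the function (\ref{phi}) appears in other coordinates in \cite{Sep}. A vertical unit shift of an endpoint changes $D$ by at most $3$, so we may take $A=0$. Let $d_m(y)=D(0,(m,y))$. Then $d_1(y)=|y|$ and
$$
d_{m+1}(y)=\min_{y'}\{d_m(y')+2\omega(m,y')+|y-y'|\}.
$$
By induction $d_m$ has increments $\pm1$, and $d_{m+1}$ is obtained by raising by $2$ the local minima $y$ with $\omega(m,y)=1$. A new local minimum can be raised at the next step, and at every second step afterwards. Hence
\begin{equation}\label{lpp}
d_m(i-j)\ge i+j\iff i+j+2G(i,j)\le m ,
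\end{equation}
where $G(i,j)$ is the last-passage time from $(1,1)$ to $(i,j)$ for independent weights equal to $k\ge0$ with probability $q(1-q)^k$.

Put $\bar G=((1-q)(i+j)+2\sqrt{(1-q)ij})/q$. For $i/j$ in a compact subset of $(0,\infty)$ and $t\le cj^{1/3}$, one has $\Pb(|G-\bar G|>tj^{1/3})\le Ce^{-ct}$ (\cite{Joh,BDMMZ}; see also \cite[Section 2.1]{CLW} and, for the uniformity in the direction, \cite{BGHH}). Solving $i+j+2\bar G=m$ gives $i+j=m\vp((i-j)/m)$. Thus
$$
\Pb\bigl(|d_m(y)-m\vp(y/m)|>tm^{1/3}\bigr)\le Ce^{-ct}
$$
for $t\le cm^{1/3}$, locally uniformly in $|y/m|<p_*$. Azuma's inequality gives the same bound for larger $t$, since changing one column changes $d_m$ by at most $2$. We conclude by using $\vp''>0$.
\end{proof}

We need this estimate for all paths at once. The proof follows the chaining method of \cite{BSS}.

\begin{lem}\label{Z}
Let $I=[x',x'+m]$ and let $l$ be an affine function of slope $p$, $|p|\le p_2$. There is a random variable $Z=Z(I,l)\ge1$, depending only on the columns $x'\le x<x'+m$, with $\Eb\, e^{cZ}\le C$ and the following property. Every path $u$ on $I$ with end values within $m^{2/3}$ of $l$ satisfies
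$$
H_p(u)\ge c\min\{\|u-l\|_\infty,m\}^2/m-Zm^{1/3}.
$$
If $u$ is a geodesic, then also $H_p(u)\le Zm^{1/3}$ and $\|u-l\|_\infty\le C\sqrt Z\,m^{2/3}$.
\end{lem}

\begin{proof}
We may assume that $m$ is large. Let $\Pi$ be a set of lattice points within $m^{2/3}$ of a line of slope $p$. Let $O$ be a lattice point within distance $1$ of that line, lying to the right of every point of $\Pi$ by between $m/3$ and $3m$. We claim that
\begin{equation}\label{chain}
\sup_{A\in\Pi}D_p(A,O)\le Ym^{1/3}.
\end{equation}
Put $m_j=2^{-j}m/10$. Round $A+m_j(1,p)$ to a lattice point $A_j$ on a grid with spacings $m_j/5$ in $x$ and $m_j^{2/3}$ in $y-px$, and stop when $m_j\le C$. There are at most $C4^j$ possible pairs $(A_{j+1},A_j)$. By Proposition \ref{tails}, for large $t$ they all satisfy $D_p\le t2^{j/6}m_j^{1/3}$, except with probability $\sum_jC4^j\exp(-ct2^{j/6})$. The pairs $(A_0,O)$ are treated in the same way, and summing along the chain gives (\ref{chain}). The same holds with $O$ on the left.

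Taking $O$ at the middle of $l$ gives the upper bound for geodesics. For the lower bound let $A,B$ be the endpoints of $u$ and, for $|i|\le\eta_0m^{1/3}$, let $\Pi_i$ consist of the points over $I$ within $m^{2/3}$ of $l+im^{2/3}$. Take $O^-$ on $l$ at distance $m$ to the left of $I$, and $O_i$ on $l+im^{2/3}$ at distance $m$ to its right. For all $A'\in\Pi_i$,
$$
D_p(A,A')\ge D_p(O^-,O_i)-D_p(O^-,A)-D_p(A',O_i)\ge(ci^2-Y_i)m^{1/3},
$$
and likewise for $D_p(A',B)$. If $u$ enters or jumps across $\Pi_i$, then $H_p(u)\ge D_p(A,A')+D_p(A',B)-2$ for some $A'\in\Pi_i$. The variable $\sup_i(Y_i-ci^2/2)$ has an exponential tail, which gives the lower bound. Let $Z\ge1$ be the least number for which both energy bounds hold. The last assertion follows from them, since a geodesic has $\|u-l\|_\infty\le Cm$.
\end{proof}

We apply the lemma with $l$ obtained from the chord of $u$ by rounding its end values, to multiples of $m^{2/3}$ unless otherwise stated. Let $l'$ be any other affine function, of slope $|p'|\le p_2$, with $\osc(u-l')\le Cm$. Since $\vp''>0$, the lemma gives
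\begin{equation}\label{osc}
H_{p'}(u)\ge\frac cm\osc(u-l')^2-CZm^{1/3},
\end{equation}
and for geodesics $H_{p'}(u)\le Cr^2/m+CZm^{1/3}$, where $r$ is the increment of $u-l'$ over $I$.

\subsection{The scaling limit of the energies}

The directed landscape \cite{DOV} is a random continuous function $\cL(y,s;y',s')$, $s<s'$. The function $-\cL$ satisfies the triangle inequality and has geodesics. Its restrictions to disjoint intervals of $s$ are independent, and its law is invariant under reversal of $s$. Replacing $y,y'$ by $y+bs,y'+bs'$ changes $-\cL$, in law, by $2b(y'-y)+b^2(s'-s)$. For a continuous function $\pi$ on a compact interval set
$$
\cH(\pi)=\sup\sum_i-\cL(\pi(s_{i-1}),s_{i-1};\pi(s_i),s_i),
$$
the supremum being over all partitions, or equivalently over dyadic ones. This functional is lower semicontinuous and additive over subintervals. By \cite[Corollary 10.7]{DOV}, on functions with bounded end values it is bounded below and has compact sublevels for the uniform topology.

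Define $\sigma(p)>0$ by
\begin{equation}\label{sigma}
\sigma(p)^3=2\vp''(p)(1-p^2)(\vp(p)^2-p^2).
\end{equation}
The {\em frame} $(x_0,y_0,p,\ell)$ is the change of variables
$$
x=x_0+\ell s,\qquad u(x)=y_0+p\ell s+\w\,\pi(s),\qquad \w=\bigl(2\sigma(p)/\vp''(p)\bigr)^{1/2}\ell^{2/3},
$$
together with the division of $H_p$ and $D_p$ by $\sigma(p)\ell^{1/3}$. Points are rounded to the lattice and paths are interpolated affinely.

\begin{prop}\label{gamma}
Consider a sequence of frames, indexed by $m$, with $\ell\to\infty$ and $|p|\le p_1$. Fix an integer $L$, and let $\cH_m$ be the rescaled energies on $[-L,L]$. Along a subsequence, the media and $\cL$ can be realized on one probability space so that almost surely:
\begin{itemize}
\item[\rm(a)] for all rational $s<s'$, the rescaled $D_p$ converges to $-\cL(\cdot,s;\cdot,s')$ locally uniformly, and geodesics with bounded rescaled end values are uniformly bounded;
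\item[\rm(b)] if rescaled paths $\pi_m$ are uniformly bounded, then $\cH_m(\pi_m)$ is bounded below; if it is also bounded above, then $(\pi_m)$ is precompact for uniform convergence; and if $\pi_m\to\pi$, then $\cH(\pi)\le\liminf\cH_m(\pi_m)$;
\item[\rm(c)] given a continuous $\pi$ and lattice end values converging to those of $\pi$, there are paths $\pi_m\to\pi$ with these end values and $\limsup\cH_m(\pi_m)\le\cH(\pi)$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1: convergence in law.} The recursion for $d_m$ is that of a degenerate stochastic six-vertex model, and for fixed $p$ the convergence is essentially contained in \cite{ACH}. Since $p$ varies, we deduce it from two other results. First, along any sequence of directions converging inside the quadrant, rescaled geometric last-passage times converge in law to $\cL$, locally uniformly \cite{DV,DNV}. Second, by \cite{DZ}, a random function on rational points has the law of $\cL$ if it has the same triangle inequality and independence property, and the same law of
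\begin{equation}\label{marg}
\max_{i,j}\{r_i+\cL(y_i,s;y'_j,s')+r'_j\}
\end{equation}
for all $s<s'$ and all finite families $(y_i,r_i)$, $(y'_j,r'_j)$.

The first two properties hold on the lattice. For the third, take even sites $A_i$ in one column and even integers $k_i$. The function $\min_i\{k_i+D(A_i,\cdot)\}$ evolves by the same rule as $d_m$, starting from a minimum of wedges. So the event that it exceeds given levels at finitely many points of a column is the intersection of the events in (\ref{lpp}) over all pairs of a wedge and a target, for a single array of geometric weights. The first result then gives the limit law (\ref{marg}).

To identify the constants, recall from \cite{Joh} that $(G-\bar G)/\Sigma$ converges to the Tracy--Widom law, where
$$
\Sigma^3=q^{-3}\sqrt{(1-q)/(ij)}\,\bigl(\sqrt i+\sqrt{(1-q)j}\bigr)^2\bigl(\sqrt j+\sqrt{(1-q)i}\bigr)^2 .
$$
At fixed $y$ we have $\partial_m(m\vp(y/m))=((\vp^2-p^2)/(1-p^2))^{1/2}$. The product of this factor and $2\Sigma$, at $i+j=m\vp(p)$ and $i-j=mp$, is $\sigma(p)m^{1/3}$. The unit $\w$ is fixed by the curvature, through $\frac12\vp''\w^2/\ell=\sigma\ell^{1/3}$.

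With one endpoint fixed, tightness in the other endpoint follows from (\ref{lpp}), the first result and reflection symmetry. By (\ref{exch}), the increments of $D$ in one endpoint are monotone in the other. This gives tightness in both.

\smallskip
{\bf Step 2: paths.} Let $\bar Z_{j,R}$ be the largest of the variables $Z$ for dyadic intervals of rescaled length $2^{-j}$ and rounded chords of rescaled height at most $R$. There are at most $C_R8^j$ of them. So $\bar Z_{j,R}$ is tight, and by the Borel--Cantelli lemma its limits are almost surely $O(j)$ for each $R$. Apply Skorokhod's theorem to the rescaled $D_p$ together with these variables and the analogous ones for all rational intervals. This gives (a). By (\ref{osc}),
$$
c\,2^j\sum_J(\osc_J\pi_m)^2\le\cH_m(\pi_m)+C2^{2j/3}\bar Z_{j,R},
$$
where $J$ runs over the dyadic intervals of length $2^{-j}$. This gives the lower bound and the compactness in (b). The lower limit follows from (a), applied on each partition. For (c), join by geodesics the values of $\pi$ at the dyadic points of order $j$. The limit energy is at most $\cH(\pi)$, and in the limit the geodesics are within $O(\sqrt j\,2^{-2j/3})$ of their chords. A diagonal argument concludes.
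\end{proof}

\subsection{The time-discrete scheme}

Let $\e=1/N$ with $N$ an integer, and let $\tau=\tau(\e)\to0$. We use lattice coordinates in the strip $\{0,\dots,N\}\times\Z$. For subsets $E,F$ of the strip, let $P(E)$ be the sum of $c_{ij}$ over the bonds of the strip with exactly one end in $E$. Let $d(i,\partial F)$ be the $\ell^1$ distance of $i$ from $F$ if $i\notin F$, and from its complement if $i\in F$. The functional in (\ref{atw}) is
$$
\e P(E)+\frac{\e^3}{\tau}\sum_{i\in E\triangle F}d(i,\partial F)=\e\Bigl(P(E)+\frac1T\sum_{i\in E\triangle F}d(i,\partial F)\Bigr),\qquad T:=\tau N^2 .
$$
Fix a $p_0$-Lipschitz function $U_0$ on $[0,1]$. Let $u_0(x)$ be an integer nearest to $NU_0(x/N)$ and let $E_0=\{y\le u_0(x)\}$. The set $E_{k+1}$ is any minimizer, with $F=E_k$, among the sets that differ from $E_0$ at finitely many sites, none of them in the columns $0$ and $N$.

We say that {\em the scheme converges to $U$} if for all $\delta,t_0>0$, with high probability, every choice of minimizers satisfies
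$$
\{\e y\le U(\e x,k\tau)-\delta\}\subseteq E_k\subseteq\{\e y\le U(\e x,k\tau)+\delta\}\qquad\hbox{for }k\tau\le t_0 .
$$

\section{Motion of a graph}\label{graph}

Up to a constant, the distance term is the sum over $E$ of the signed distance from $F$, which decreases as $F$ grows. Since $P$ is submodular, there are a smallest and a largest minimizer, both increasing in $F$. Every discrete motion therefore lies between two {\em extremal} ones, and it suffices to study these.

\begin{prop}\label{paths}
An extremal motion consists of subgraphs of paths $u_k$, and
\begin{equation}\label{lip}
|u_k(x)-u_k(x')|\le|x-x'|+2 .
\end{equation}
Moreover, with high probability, for all $k,x,x'$,
\begin{equation}\label{slope}
|u_k(x)-u_k(x')|\le p_0|x-x'|+3N^{0.7}.
\end{equation}
\end{prop}

\begin{proof}
Let $E_k$ be a subgraph, and rearrange each column of a minimizer into a half-line, adding as many sites as are removed. The cost of the horizontal bonds does not increase. Neither does the distance term, because the signed distance is nondecreasing in $y$. A modified column had at least three broken vertical bonds and now has one, of strength at most $3$. So the new set is a minimizer, and an extremal minimizer must coincide with its rearrangement.

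The estimates follow from a version of Sturm's principle on intersections. Let $\Gamma$ be a geodesic on $[0,N]$. Each maximal interval on which $u_{k+1}>\Gamma$ contains a point where $u_k>\Gamma$. This is clear if the interval contains $0$ or $N$. In the other case, if there were no such point, lowering $u_{k+1}$ to $\Gamma$ on the interval would decrease the distance term and, by (\ref{exch}), would not increase $H$. The same holds with the inequalities reversed. Hence, for geodesics $\Gamma\le\Gamma'$, the scheme preserves the property
$$
\hbox{there are no $x<x'$ with $u_k(x)<\Gamma(x)$ and $u_k(x')>\Gamma'(x')$.}
$$
It holds at $k=0$ for the geodesics $\Gamma(x)=\Gamma'(x)=x+2j$, and this gives one half of (\ref{lip}). Next let $\Gamma_j$, $|j|\le CN$, be geodesics with endpoints nearest to the lines $p_0x+jN^{0.7}$. By Lemma \ref{Z}, with high probability they all stay within $N^{0.7}/4$ of these lines. The property then holds at $k=0$ for each pair $\Gamma_j,\Gamma_{j+1}$, which gives one half of (\ref{slope}). The other halves are symmetric.
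\end{proof}

By (\ref{lip}), the $j$-th site above or below the interface has distance $d$ between $\max\{1,j-2\}\ge j/3$ and $j$. Put $\delta_k=u_k-u_{k-1}$. Comparing $u_k$ with $u_{k-1}$ we get
\begin{equation}\label{diss}
\sum_k\sum_x\delta_k(x)^2\le6TH(u_0)\le CNT .
\end{equation}
Comparing it with $u_k+e$, where $e$ is any path vanishing at the ends of an interval $I$, we get
\begin{equation}\label{min}
H(u_k;I)-H(u_k+e;I)\le\frac1T\sum_{x\in I}\Bigl(\delta_ke+\frac12e^2+|e|+3|\delta_k|+1\Bigr).
\end{equation}

Suppose now that $\tau\ge\gamma_0\sqrt\e$ for some $\gamma_0>0$. For a large constant $C_1$ set
$$
M=\lceil C_1N^{1/4}\rceil,\qquad n=N/M,\qquad x_j=\lfloor jn\rfloor,\qquad I_j=[x_{j-1},x_{j+1}]\quad(0<j<M).
$$
Let $n^{2/3}h_{j,k}$ be the maximal distance of $u_k$ from its chord on $I_j$, and let $v_{j,k}^2=n^{-1}\sum_{I_j}(\e\delta_k/\tau)^2$. These quantities measure the macroscopic curvature and velocity. For a path $u$, let $Z_j(u)$ be the sum of the variables $Z$ for $I_j$ and its two halves, with the values $u(x_i)$ rounded to multiples of $n^{2/3}$. By (\ref{slope}), the chords of $u_k$ on these intervals have slope at most $p_0+o(1)$ in absolute value.

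\begin{prop}\label{apriori}
If $C_1$ is large enough, then with high probability
$$
\sum_j\bigl(h_{j,k}^2+Z_j(u_k)\bigr)\le C\sum_j(1+v_{j,k}^2)\quad\hbox{for all }k\ge1,\qquad\frac\tau M\sum_{j,k}v_{j,k}^2\le C .
$$
\end{prop}

\begin{proof}
The second bound is (\ref{diss}). For the first we use a union bound, as for greedy lattice animals \cite{CGGK}. Write the rounded values as $n^{2/3}i_j$ and put $\Delta_j=i_{j+1}-2i_j+i_{j-1}$. For a fixed sequence $(i_j)$ the $Z_j$ with $j$ of given parity are independent, so $\Eb\exp(c\sum Z_j)\le C^M$. The sum of $\prod_j(2+|\Delta_j|)^{-2}$ over all sequences with $|i_0|,|i_1|\le N$ is at most $N^2C^M$. Since $M\gg\log N$, Markov's inequality shows that with high probability
\begin{equation}\label{entropy}
\sum_jZ_j(u)\le C\sum_j\log(2+|\Delta_j|)
\end{equation}
for all paths with $|u|\le CN$ whose chords have slopes in $[-p_1,p_1]$.

Apply (\ref{min}) on $I_j$ with $u_k+e$ a geodesic, and drop the indices. We have $|e|\le Cn^{2/3}(h+\sqrt Z)$ and $T^{-1}\sum|\delta_k|\le Cn^{-1/3}v$. By (\ref{osc}),
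$$
ch^2\le CZ+Cv(h+\sqrt Z)+C\frac{n^2}T(h^2+Z).
$$
Since $n^2/T\le1/(C_1^2\gamma_0)$, for large $C_1$ this gives $h^2\le C(Z+v^2)$. Sum over $j$, use (\ref{entropy}) with $|\Delta_j|\le C(1+h_{j,k})$, and absorb the logarithms.
\end{proof}

\subsection{Pinning}\label{pinning}

In this subsection there is no lower bound on $\tau$.

\begin{prop}\label{pin}
There is $c_*=c_*(q,p_0)>0$ with the following property. Let $\Lambda>0$, and let $\Psi\in C^{1,1}(\R)$ satisfy $|\Psi'|\le p_0$, $|\Psi''|\le\Lambda$ and $U_0\le\Psi$. If $\tau\le c_*\Lambda^{-3/2}\sqrt\e$, then for every $\delta>0$, with high probability,
$$
\e u_k(x)\le\Psi(\e x)+\delta\qquad\hbox{for all $x$ and all $k\ge0$.}
$$
The symmetric statement holds from below.
\end{prop}

\begin{proof}
As in \cite{DDS}, we glue local stationary barriers. Here they come from local minima of the energy, and the gluing is repeated over many scales. Let $R$ be large and $\eta$ small, to be chosen in this order. Put $\kappa=\Lambda/N$, let $L_0$ be a multiple of $32$ nearest to $(R/\kappa)^{3/4}$, and set
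$$
S=\eta L_0^2,\qquad L_i=6^iL_0,\qquad h_i=2^{-i}\kappa L_i^2/100 .
$$
Thus $h_0=(1+o(1))RL_0^{2/3}/100$. We only use $i\le i_*$, the first index with $L_{i_*}\ge N$. Let $\mathcal C_i$ be the class of $g\in C^{1,1}(\R)$ with
$$
|g''|\le(1+2^{-i})\kappa,\qquad|g'|\le p_1-2^{-i}\kappa L_i .
$$
An {\em $i$-barrier} for $g$ on an interval of length $2L_i$ is a path $b$ with $|b-g|\le h_i$ such that
\begin{equation}\label{barrier}
H(w)+\frac1S\sum_x(w-b)^2\ge H(b)
\end{equation}
for all paths $w$ with the same end values and $b\le w\le g+3h_i$. Its existence depends only on the medium between $g-h_i$ and $g+3h_i$. Let $\varrho_i$ be the supremum, over intervals and $g\in\mathcal C_i$, of the probability that there is none.

\smallskip
{\bf Step 1: $\varrho_0\le1/100$.} Divide the interval into $64$ equal parts. Let $b$ minimize $H$ among paths with end values $\lfloor g\rfloor$ and with $|b-g|\le L_0^{2/3}$ at the interior nodes. It is a geodesic on each part, and $g$ is within $h_0/10$ of its chords. By Lemma \ref{Z}, for large $R$ we have $|b-g|\le h_0$ with probability at least $199/200$.

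We claim that the probability that this holds and (\ref{barrier}) fails tends to $0$ as $\eta,\kappa\to0$, uniformly in $g$ and the interval. Take any sequence of such data. Apply Proposition \ref{gamma} to the frames with $\ell=L_0$ that are tangent to $g$ at the midpoint. We may assume that the slopes and the rescaled functions $g$ converge. Limits of the rescaled node values of $b$ then minimize
$$
\sum_j-\cL(y_{j-1},s_{j-1};y_j,s_j)
$$
over a deterministic product of nondegenerate intervals.

Almost surely every minimizer is interior. To see this, minimize over all variables but one. The result is minus the sum of two independent functions of the form $y\mapsto\sup_{y'}\{r(y')+\cL(y',s';y,s)\}$, with $r$ bounded above and equal to $-\infty$ outside a compact set. By \cite[Theorem 1.2]{SV}, on compact intervals the law of the increments of such a function is absolutely continuous with respect to Brownian motion. A Brownian motion does not attain its minimum at an end of a given interval.

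Suppose that paths $w$ violate (\ref{barrier}) along a subsequence. Then $H(w)<H(b)$, and by Proposition \ref{gamma}(b) the rescaled $\int(w-b)^2$ is $O(\eta)$. By compactness the rescaled $w-b$ tends to $0$ uniformly. So $w$ eventually satisfies the constraints at the nodes, contradicting the minimality of $b$. This proves the claim.

\smallskip
{\bf Step 2: gluing.} Let $g\in\mathcal C_{i+1}$, and let $z_0,\dots,z_{12}$ divide an interval $I$ of length $2L_{i+1}$ into equal parts. Put $J_j=[z_j-L_i,z_j+L_i]$. Add to $g$ the function $2^{-i-2}\kappa(x-z_j)^2$, continued affinely outside $J_j$, and one of the constants $0$ and $5h_i$. Both resulting functions are in $\mathcal C_i$, and the events that they have an $i$-barrier on $J_j$ are independent. Except with probability $13\varrho_i^2$, for each $j$ one of them, called $g_j$, has a barrier $b_j$.

On $I$ let $\psi=\min_jg_j$ and $b(x)=\min\{b_j(x):x\in J_j\}$. We have $g\le\psi\le g+12h_i$, whereas $g_j\ge g+25h_i$ at the ends of $J_j$ and outside it. Hence $|b-\psi|\le h_i$ and $|b-g|\le13h_i\le h_{i+1}$.

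Let $w$ minimize the left-hand side of (\ref{barrier}) among the competitors at level $i+1$, with $\sum w$ least among minimizers. Suppose that
\begin{equation}\label{reach}
w\le\psi+3h_i .
\end{equation}
Then $w\le b_j$ at the ends of $I\cap J_j$, and $w\vee b_j$ is a competitor for $b_j$. By (\ref{exch}),
$$
H(w\wedge b_j)\le H(w)+\frac1S\sum(w-b_j)_+^2 .
$$
As $b\le b_j$, it follows that $w\wedge b_j$ is also a minimizer. So $w\le b_j$ for all $j$, that is, $w=b$, and $b$ is an $(i+1)$-barrier.

\smallskip
{\bf Step 3: proof of (\ref{reach}).} Let $K$ be a large integer, fixed before $R$. Put $m=\lfloor L_0/(20(K+1))\rfloor$ and $r=(i+1)h_0/2$. Then $r\le h_i/2$, $\kappa(K+1)^2m^2\le r/2$ and $r/m\to0$. Consider the variables $Z$ for the intervals of the mesh $m\Z$ within $L_i$ of $I$ and the rounded chords within $Ch_{i+1}$ of $g$. There are at most $C^{i+1}R^2$ of them, and $r^2K^{-2}m^{-4/3}\ge c(i+1)^2R^2$. For large $R$, except with probability $2^{-i}/400$, they are all at most $r^2K^{-2}m^{-4/3}$. We assume this.

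Suppose that $\mu=\max(w-\psi)>3h_i$ is attained at $x^*$, where $\psi=g_j$. Let $l$ be the tangent to $g_j+\mu$ at $x^*$, and $p$ its slope. Let $\bar x$ be an end of a mesh interval containing $x^*$, and $J=[\bar x-Km,\bar x+Km]$. On $I\cap J$,
$$
w\le l+r/2,\qquad b\le l-2h_i+r/2,\qquad w(x^*)=l(x^*).
$$
Let $\Gamma$ join by geodesics the integer parts of $l+r(2|x-\bar x|/(Km)-1)$ at the mesh points of $J$. It stays within $Cr/K$ of this function, and $H_p(\Gamma)\le Cr^2/(Km)$; from here on $C$ is independent of $K$. Also $\Gamma\ge b+h_i/2$, and $\Gamma\ge w$ at the ends of $I\cap J$. Comparing $w$ with $w\wedge\Gamma$ and using (\ref{exch}), we obtain
$$
H_p(w\vee\Gamma;J)+\frac{h_i}S\sum(w-\Gamma)_+\le\frac{Cr^2}{Km}.
$$
Apply (\ref{osc}) on each mesh interval $J'\subset J$. This gives
$$
\frac cm\sum_{J'}\osc_{J'}(w\vee\Gamma-l)^2+\frac{h_i}S\sum(w-\Gamma)_+\le\frac{Cr^2}{Km}.
$$
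For large $K$ each oscillation is at most $r/4$. On the mesh interval containing $x^*$ we thus have $w\vee\Gamma\ge l-r/4$, while $\Gamma\le l-r/2$. Hence $\sum(w-\Gamma)_+\ge rm/4$, and so $m^2\le CS$. This is false for small $\eta$, and (\ref{reach}) is proved.

\smallskip
{\bf Step 4: conclusion.} We have shown that $\varrho_{i+1}\le13\varrho_i^2+2^{-i}/400$, so $\varrho_i\le2^{-i}/100$. Since $6^{i_*}\asymp N^{1/4}$, we have $\varrho_{i_*}\to0$ and $N^{0.9}\le h_{i_*}=o(N)$. With high probability the function $g=N\Psi(\cdot/N)+\delta N/2\in\mathcal C_{i_*}$ has a barrier $b\ge u_0$ on an interval containing $[0,N]$.

Take $c_*=\eta R^{3/2}/7$, so that $6T<S$. By (\ref{lip}) and (\ref{diss}), $\|\delta_k\|_\infty\le C(1+NT)^{1/3}\le CN^{5/6}$. So if $u_k\le b$, then $u_{k+1}\vee b$ is a competitor in (\ref{barrier}). By (\ref{exch}), replacing $u_{k+1}$ by $u_{k+1}\wedge b$ increases $H$ by at most $S^{-1}\sum(u_{k+1}-b)_+^2$. It decreases the distance term by at least $(6T)^{-1}\sum(u_{k+1}-b)_+^2$. Hence $u_{k+1}\le b$, and we conclude by induction.
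\end{proof}

\subsection{The effective velocity}\label{velocity}

Let $\tau/\sqrt\e\to\gamma\in(0,+\infty)$. From now on we use frames with $\ell=(T\vp''(p))^{1/2}$, in which $\frac1{2T}\sum\delta_k^2$ becomes $\int(\pi_k-\pi_{k-1})^2$. By (\ref{sigma}), $\e\w/\tau$ tends to the function $a(p)$ of (\ref{law}). A macroscopic second derivative $X$ and velocity $V$ therefore become, in the limit,
\begin{equation}\label{jet}
\mathcal J(p,X,V)=\Bigl(\frac{\vp''(p)X}{a(p)},\frac V{a(p)}\Bigr).
\end{equation}

An {\em $F$-flow} on $[-L,L]$ is a sequence with $\pi_0\in L^\infty$ in which each $\pi_{k+1}$ minimizes
\begin{equation}\label{cell}
\cH(\pi)+\int_{-L}^L(\pi-\pi_k)^2\,ds-2F\int_{-L}^L\pi\,ds
\end{equation}
among continuous functions with its own end values. If $F<F'$, an $F$-flow lying below an $F'$-flow at $k=0$ and at the ends lies below it everywhere. Indeed, exchanging the two arcs over an interval where the order first fails would decrease the sum of the two functionals.

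\begin{defn}[Effective velocity]\label{deff}
For integer $L$, let $\pi_k^{L,F}$ be the $F$-flow with zero initial and end values obtained by choosing the largest minimizer at each step. We set
\begin{equation}\label{formula}
f(F)=\limsup_{t\to0^+}\ \limsup_{L\to\infty}\ \frac{\med\pi^{L,F}_{\lfloor tL^2\rfloor}(0)}{tL^2},
\end{equation}
where $\med$ is the smallest median.
\end{defn}

The function $f$ is nondecreasing; we shall see that it is finite. We call a pair $(F,v)\in\R^2$ {\em fast} if $v>f(F^+)$ and {\em slow} if $v<f(F^-)$. Both are open conditions. The remaining pairs form the {\em graph} $\mathcal G$ of $f$, which is maximal monotone if it is not empty.

Given $(F,v)$ and $\theta,t>0$, let $\cA_L(x_0,y_0,p)$ be the following event. There exist paths $u_k$, $0\le k\le tL^2$, on $I=[x_0-L\ell,x_0+L\ell]$ which satisfy (\ref{min}) for $k\ge1$ and whose rescalings satisfy
\begin{equation}\label{tube}
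|\pi_k(s)-Fs^2/2-vk|\le\theta L^2 .
\end{equation}
This event depends only on the columns in $I$.

\begin{prop}\label{half}
If $(F,v)$ is fast or slow, there are $\theta,t\in(0,1)$ and infinitely many $L$ such that
$$
\limsup_{\e\to0}\ \sup\bigl\{\Pb(\cA_L(x_0,y_0,p)):x_0,y_0\in\R,\ |p|\le p_1\bigr\}\le\frac12 .
$$
\end{prop}

\begin{proof}
Apply Proposition \ref{gamma} to any sequence of frames, and suppose that $\cA_L$ occurs infinitely often. Comparison with geodesics in (\ref{min}) bounds the energies for $k\ge1$. Along a subsequence these paths converge uniformly, and $\pi_0$ converges weakly$^*$. By Proposition \ref{gamma}(b),(c) we may pass to the limit in (\ref{min}), whose last three terms vanish after rescaling. By Fatou's lemma, the upper limit is at most the probability $\varrho$ that some $0$-flow satisfies (\ref{tube}).

Let $g$ be a quadratic polynomial, and $g_m$ its piecewise affine interpolation with mesh $1/m$. By independence and shear invariance, $\cH(\cdot+g_m)$ has the law of $\pi\mapsto\cH(\pi)-2\int\pi\,dg_m'$, up to terms depending only on the end values. So with probability $\varrho$ there is a flow, with the measure $dg_m'$ in place of $F\,ds$, such that $\pi_k+g_m$ satisfies (\ref{tube}). If this happens for infinitely many $m$, we pass to the limit as before. We use the compactness of the sublevels of $\cH$, and adjust the end values of competitors by short geodesics. Thus, with probability at least $\varrho$, there is a $g''$-flow such that $\pi_k+g$ satisfies (\ref{tube}).

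Let $(F,v)$ be fast. Choose $F<F''<F'$ and $v'$ with $f(F')<v'<v$. Choose $t$ with $2|v|t<F''-F$ and such that the median in (\ref{formula}), for $F'$, is at most $v'tL^2$ for infinitely many $L$. Let $2\theta<(v-v')t$ and $g=F''s^2/2+\theta L^2$. The $F''$-flow above is nonpositive at $k=0$ and at the ends, so it lies below $\pi^{L,F'}_k$. For $k=\lfloor tL^2\rfloor$ and large $L$ this gives
$$
\pi_k^{L,F'}(0)\ge vk-2\theta L^2>v'tL^2 .
$$
Hence $\varrho\le1/2$. For a slow pair, choose $F'<F''<F$ and $v<v'<f(F')$, take $g=F''s^2/2-\theta L^2$, and reverse the comparison.
\end{proof}

\subsection{The homogenized limit motion}\label{limit}

A {\em solution} of (\ref{law}) is a continuous function $U$ on $[0,1]\times[0,\infty)$, equal to $U_0$ for $t=0$ and for $x\in\{0,1\}$, such that $|U_x|\le p_0$, the derivatives $U_t$ and $U_{xx}$ are locally square integrable in the interior, and
$$
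\mathcal J(U_x,U_{xx},U_t)\in\mathcal G\qquad\hbox{almost everywhere.}
$$
We write $\mathcal J[U]$ for the left-hand side.

\begin{thm}[The critical regime]\label{main}
Let $\tau/\sqrt\e\to\gamma\in(0,+\infty)$, and let $f$ be given by Definition {\rm\ref{deff}}. Then {\rm(\ref{law})} has a unique solution $U$, and the scheme converges to $U$.
\end{thm}

\begin{proof}
We use countably many events of high probability: those of Propositions \ref{paths} and \ref{apriori}, and those of Step 3, which depend only on the medium. Every sequence $\e\to0$ has a subsequence along which, almost surely, each of them holds eventually. We fix such a realization and one of the extremal motions. It suffices to prove that every limit point is a solution and that solutions are unique.

\smallskip
{\bf Step 1: compactness.} Let $U^\e(x,t)=\e u_{\lfloor t/\tau\rfloor}(\lfloor Nx\rfloor)$. By (\ref{diss}), $\|U^\e(t)-U^\e(t')\|_{L^2}^2\le C(|t-t'|+\tau)$. Together with (\ref{slope}), this shows that a subsequence converges locally uniformly to a continuous $U$ with the required data and $|U_x|\le p_0$.

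Put $\rho=1/M$, so that $\rho^2\asymp\tau\asymp\e n^{2/3}$. Interpolate bilinearly the values $\e u_k(x_j)$ at the points $(j\rho,k\tau)$, and average in $x$ over intervals of length $\rho$. Call the result $W$. On $I_j$, $\delta_k$ is within $n^{2/3}(h_{j,k}+h_{j,k-1})$ of an affine function, so $|\delta_k|\le Cn^{2/3}(v_{j,k}+h_{j,k}+h_{j,k-1})$ there. Proposition \ref{apriori} now gives, away from the boundary,
\begin{equation}\label{W}
|W_x|\le p_0+o(1),\qquad|W_{xx}|+|W_t|+\rho^{-2}|U^\e-W|\le B^\e,
\end{equation}
where $B^\e$ is constant on cells of size $\rho\times\tau$ and bounded in $L^2_{\rm loc}$. In particular $U_t,U_{xx}\in L^2_{\rm loc}$. Fix a compact rectangle $Q\subset(0,1)\times(0,t_0)$, with $t_0\ge1$.

\smallskip
{\bf Step 2: approximation by polynomials.} This is a form of quantitative differentiation (compare \cite{Dor}). Let $\phi$ be an even mollifier, and let $W^L$ be the mollification of $W$ at scales $L\rho$ in $x$ and $(L\rho)^2$ in $t$. For $z\in Q$ put
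$$
P_z(z+(x',t'))=W(z)+W^L_x(z)x'+\tfrac12W^L_{xx}(z)x'^2+W^L_t(z)t' .
$$
Let $Q_r(z)=z+[-r,r]\times[-r^2,r^2]$. We claim that, along a subsequence, for every $R$
\begin{equation}\label{flat}
\lim_{L\to\infty}\limsup_{\e\to0}\int_Q(L\rho)^{-4}\sup_{Q_{RL\rho}(z)}|U^\e-P_z|^2\,dz=0 .
\end{equation}
Let $\chi$ be a cutoff equal to $1$ near $Q$, and let $\Theta=(\partial_t-\partial_x^2)(\chi W)$. The images of the measures $|\hat\Theta|^2d\xi\,d\varsigma$ under $(\xi,\varsigma)\mapsto(\rho\xi,\rho^2\varsigma)$ have bounded mass, and we may assume that they converge weakly$^*$ to a finite measure $\mu$. Set
$$
R_z(x',t')=(L\rho)^{-2}(W-P_z)\bigl(z+(L\rho x',(L\rho)^2t')\bigr).
$$
As a function of $z$, this is obtained from $\Theta$ by the multiplier $\mathfrak m(L\rho\xi,(L\rho)^2\varsigma)$, where
$$
\mathfrak m(\xi,\varsigma)=\frac{e^{i(\xi x'+\varsigma t')}-1-\hat\phi(\xi,\varsigma)(i\xi x'-\xi^2x'^2/2+i\varsigma t')}{i\varsigma+\xi^2}.
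$$
This function is continuous and tends to $0$ both at the origin and at infinity. So $\int|\mathfrak m(L\xi,L^2\varsigma)|^2d\mu\to0$ by dominated convergence. Hence $\int_Q\|R_z\|^2_{L^2(Q_R(0))}dz$ tends to $0$ in the iterated limit. In one space dimension the embedding of the parabolic space $W^{2,1}_2$ into $C^0$ is compact, so for each $\eta>0$
$$
\|R_z\|_\infty\le\eta\bigl(\|\partial_{x'}^2R_z\|_2+\|\partial_{t'}R_z\|_2\bigr)+C_\eta\|R_z\|_2 .
$$
By (\ref{W}) the bracket is bounded in $L^2(dz)$. This proves (\ref{flat}) with $W$ in place of $U^\e$. Each box meets $O(L^3)$ cells, so $U^\e-W$ contributes $O(1/L)$, and (\ref{flat}) follows.

The same argument, with the multiplier $\hat\phi(L\xi,L^2\varsigma)-\hat\phi(L'\xi,L'^2\varsigma)$, gives
\begin{equation}\label{cauchy}
\lim_{L,L'\to\infty}\limsup_{\e\to0}\|(\partial_x,\partial_x^2,\partial_t)(W^L-W^{L'})\|_{L^2(Q)}=0 .
\end{equation}

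\smallskip
{\bf Step 3: wrong velocities are rare.} Let $(F,v)$ be fast or slow, and let $\theta$ be given by Proposition \ref{half}. We claim that
\begin{equation}\label{rare}
\lim_{L\to\infty}\limsup_{\e\to0}\bigl|\{z\in Q:|\mathcal J[W^L](z)-(F,v)|<\theta/20\}\bigr|=0 .
\end{equation}
By (\ref{cauchy}) it suffices to prove this with $\theta/10$ in place of $\theta/20$, along the values of $L$ in Proposition \ref{half}.

Fix $\lambda\in(0,1)$, and an integer $C_2$ with $C_2n\ge3\ell$ for all $|p|\le p_1$. For a large integer $K$, divide $[0,N]$, up to a remainder, into $J=\lfloor M/(C_2KL)\rfloor$ {\em blocks} of length $C_2KLn$. Divide each block into $K$ equal parts. Let $\theta_1$ be a small multiple of $\theta$. Call $z\in Q$ {\em wrong} if
$$
|\mathcal J[W^L](z)-(F,v)|<\theta/10\qquad\hbox{and}\qquad|U^\e-P_z|\le\theta_1(L\rho)^2\ \hbox{ on }Q_{RL\rho}(z).
$$
Here $R=R(K)$ is so large that the box covers the block of $z$ during the next $L^2$ steps. By (\ref{flat}), it suffices to find $K$, independent of $L$, such that the wrong points have measure less than $2\lambda t_0$ for small $\e$.

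Suppose that their measure is at least $2\lambda t_0$. By Proposition \ref{apriori} and Fubini's theorem, there is a step $k$ at which $\sum_jh_{j,k}^2\le CM/\lambda$ and at least $\lambda J$ blocks contain a wrong point. We record the following data:
\begin{itemize}
\item the values of $u_k$ at the ends of all blocks, rounded to multiples of $\theta_1L^2n^{2/3}$;
\item the set of blocks that contain a wrong point;
\item for one wrong point $z$ in each of them, $\e W^L_{xx}(z)$ rounded to a multiple of $\e\theta_1/K^2$.
\end{itemize}
The absolute second differences of $u_k$ at the ends of the blocks have sum at most
$$
CKLn^{2/3}\sum_j(1+h_{j,k})\le CK^2L^2n^{2/3}J .
$$
There are at most $(CK^2)^J$ vectors in $\Z^J$ with $\ell^1$ norm $O(K^2J)$. Hence the number of possible records is at most $N^3(CK^4)^J$, where $C$ does not depend on $K$ or $L$.

On each selected block the record determines a quadratic polynomial $\bar P$, through its end values and second derivative. It is within $C\theta_1L^2n^{2/3}$ of $NP_z(\cdot/N,k\tau)$, with $C$ independent of $\theta_1$ and $K$, and its slope is $W^L_x(z)+o(1)$. If $\theta_1$ is small enough, the paths $u_k,u_{k+1},\dots$ therefore realize the event $\cA_L(x_0,\bar P(x_0),\bar P'(x_0))$ at the midpoint $x_0$ of each of the $K$ parts.

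For a fixed record these events are independent, and for small $\e$ each has probability at most $2/3$. The probability that they all occur for some record is at most
$$
N^3\bigl(CK^4(2/3)^{\lambda K}\bigr)^J .
$$
Choose $K$ so that the bracket is at most $1/2$. For fixed $L$ we have $J\asymp N^{1/4}$, so this probability tends to $0$. We include the complementary events among those fixed at the start. We do so for countably many $Q,\lambda,L$, and for countably many pairs $(F,v)$ whose discs of radius $\theta/20$ cover all fast and slow pairs. This proves (\ref{rare}) for these pairs.

\smallskip
{\bf Step 4: the limit equation.} We use compensated compactness and Minty's argument (see \cite{Ev}). Let $L=L_\e\to\infty$ so slowly that $L\rho\to0$ and each of the measures in (\ref{rare}) tends to $0$. Then $W^L\to U$ uniformly, and $W^L_x\to U_x$ in $L^2$ by interpolation. Along a subsequence, $(W^L_{xx},W^L_t)$ generates a Young measure $\nu_z$ on $Q$, with finite second moments and mean $(U_{xx},U_t)$. By Step 3, $\mathcal J(U_x(z),X,V)\in\mathcal G$ for $\nu_z$-almost every $(X,V)$. In particular $\mathcal G$ is not empty.

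We claim that
\begin{equation}\label{cov}
\int(X-U_{xx})(V-U_t)\,d\nu_z\le0\qquad\hbox{for almost every }z .
\end{equation}
Let $w=\zeta(W^L-U)$ with $\zeta$ smooth and supported in the interior of $Q$, and put $g^\pm=w_t\pm w_{xx}$. Then $g^+=\mathcal Sg^-$, where $\mathcal S$ is the multiplier $(i\varsigma-\xi^2)/(i\varsigma+\xi^2)$. It is an isometry of $L^2$, and it is bounded on $L^{3/2}$ by the parabolic Calder\'on--Zygmund estimate. The part of $g^-$ where $|g^-|>R$ has $L^{3/2}$ norm $O(R^{-1/3})$. Hence
$$
\|\min\{|g^+|,R'\}\|_2\le\|\min\{|g^-|,R\}\|_2+C(R'/R)^{1/4}.
$$
Let $\e\to0$, then $R\to\infty$, then $R'\to\infty$. We find that the left-hand side of (\ref{cov}) has nonpositive integral against $\zeta^2$, which proves the claim.

If $\mathcal J(U_x,X',V')\in\mathcal G$, then by (\ref{cov}) and monotonicity
$$
(U_{xx}-X')(U_t-V')\ge\int(X-X')(V-V')\,d\nu_z\ge0 .
$$
Since $\mathcal G$ is maximal, $\mathcal J[U]\in\mathcal G$ almost everywhere. So $U$ is a solution.

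Apply this to $U_0=\pm X(x-\frac12)^2$ with $X>0$ small. By Proposition \ref{pin} the limit is $U=U_0$, so $\mathcal G$ contains points $(F,0)$ with $F$ of both signs. Therefore
\begin{equation}\label{zero}
f=0\quad\hbox{in a neighbourhood of }0 .
\end{equation}

\smallskip
{\bf Step 5: uniqueness.} We first show that a solution $U$ is a viscosity solution: for smooth $\psi$,
\begin{equation}\label{visc}
\hbox{$\mathcal J[\psi]$ is not fast at local maxima of $U-\psi$, and not slow at local minima.}
\end{equation}
We follow \cite{Tso}. We may assume that $w=U-\psi$ has a strict local maximum at $z_0$. Fix a small rectangle around $z_0$ and $\eta>0$. There is an open set of lines $b+\xi x$, with $|\xi|<\eta$, which $w$ and its fine mollifications first touch away from the parabolic boundary of the rectangle. For a mollification, $w_{xx}\le0\le w_t$ at these contacts, and the map $(x,t)\mapsto(w_x,w-xw_x)$ has Jacobian $|w_tw_{xx}|$. The area formula bounds from below the integral of $(w_t)_+(w_{xx})_-$ over $\{|w_x|\le\eta\}$, and the bound passes to the limit. So $|U_x-\psi_x|\le\eta$, $U_{xx}\le\psi_{xx}$ and $U_t\ge\psi_t$ on a set of positive measure near $z_0$. If $\mathcal J[\psi](z_0)$ were fast, $\mathcal J[U]$ would be fast on this set. Minima are symmetric.

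Let $U,U'$ be solutions, and suppose that $U>U'$ somewhere before time $t_0$. For small $\eta$ and large $\lambda$, the function
$$
U(x,t)-U'(y,s)-\frac\lambda2\bigl(|x-y|^2+|t-s|^2\bigr)-\frac\eta{t_0-t}
$$
has an interior maximum. By \cite[Theorem 3.2]{CIL} and (\ref{visc}), there are $p,X,X'$ and $V>V'$ such that $\mathcal J(p,X,V)$ is not fast, $\mathcal J(p,X',V')$ is not slow, and
$$
X\xi^2-X'\xi'^2\le3\lambda(\xi-\xi')^2\qquad\hbox{for all }\xi,\xi' .
$$
This inequality implies that either $X<X'$ or $X=X'=0$. In the first case $V\le V'$ because $f$ is nondecreasing. In the second $V\le0\le V'$ by (\ref{zero}). Both contradict $V>V'$.
\end{proof}

The next theorem shows that no other scaling is critical.

\begin{thm}[The extreme regimes]\label{extreme}\
\begin{itemize}
\item[\rm(a)] If $\tau/\sqrt\e\to0$, the scheme converges to $U(x,t)=U_0(x)$, uniformly for all $t\ge0$.
\item[\rm(b)] If $\tau/\sqrt\e\to+\infty$, the scheme converges to the solution of $U_t=\vp''(U_x)U_{xx}$ with initial and boundary values $U_0$.
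\end{itemize}
\end{thm}

\begin{proof}
(a) Apply Proposition \ref{pin} to smooth approximations of $U_0$ from above and below.

(b) A subsequence converges uniformly to some $U$, as in Step 1 above. Let $\bar U^\e$ be piecewise constant in time and interpolate affinely the values $\e u_k(x_j)$. By Proposition \ref{apriori} its second difference quotients are bounded in $L^2_{\rm loc}$. So $\bar U^\e_x\to U_x$ in $L^2_{\rm loc}$, and $U_{xx},U_t\in L^2_{\rm loc}$.

Let $\zeta$ be a test function and $s=\pm\sqrt T\,n^{-1/3}$, so that $|s|/M=\sqrt\tau\,n^{2/3}$. Let $w$ join by geodesics the values $u_k(x_j)+\lfloor s\zeta(\e x_j,k\tau)\rfloor$. Its second differences are at most $Cn^{2/3}(1+h_{j,k})$. By (\ref{entropy}), $\sum_jZ_j(w)\le C\sum_j(1+v_{j,k}^2)$. Lemma \ref{Z} and Taylor's formula give
$$
H(w)-H(u_k)\le s\int_0^1\vp'(\bar U^\e_x)\zeta_x\,dx+Cn^{1/3}\sum_j(1+v_{j,k}^2).
$$
On $I_j$ the function $e=w-u_k$ satisfies $|e-s\zeta|\le Cn^{2/3}(h_{j,k}+Z_j(w)^{1/2})$. Since $Ns^2/T=Mn^{1/3}$ and $n^2\le T$, the right-hand side of (\ref{min}) on $[0,N]$ is at most
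$$
s\,\e\sum_x\frac{\e\delta_k}\tau\,\zeta+Cn^{1/3}\sum_j(1+v_{j,k}^2).
$$
Combine the two bounds, multiply by $\tau/|s|$ and sum over the steps in the support of $\zeta$. The total error is at most $CMn^{1/3}/|s|\le C(\sqrt\e/\tau)^{1/2}\to0$. Using both signs of $s$, we obtain $\iint(U_t\zeta+\vp'(U_x)\zeta_x)=0$. Uniqueness follows as in Step 5 above, with $f(F)=F$.
\end{proof}

\section{Properties of the velocity function}\label{props}

\begin{prop}
The function $f$ is finite, its graph $\mathcal G$ is symmetric about the origin, and $f(F)/F\to1$ as $|F|\to\infty$. There is $F_c\in(0,+\infty)$ such that $(F,0)\in\mathcal G$ if and only if $|F|\le F_c$.
\end{prop}

\begin{proof}
Let $U^\gamma$ be the limit motion from a convex, nonaffine datum. By Theorems \ref{main} and \ref{extreme}(b) and a diagonal argument, $U^\gamma\to U^\infty$ locally uniformly as $\gamma\to\infty$. The function $U^\infty$ is smooth in the interior. Choose $z_0$ with $U^\infty_{xx}(z_0)>0$. With the function $a$ corresponding to $\gamma$, we have $\mathcal J[U^\infty](z_0)=(F_\gamma,F_\gamma)$, where $F_\gamma$ is a positive multiple of $\gamma^{2/3}$. Apply (\ref{visc}) to $U^\gamma$ and $\psi=U^\infty\pm|z-z_0|^4$. The contact points tend to $z_0$, so for every $\eta>0$ and all large $\gamma$
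$$
f((1+\eta)F_\gamma)\ge(1-\eta)F_\gamma,\qquad f((1-\eta)F_\gamma)\le(1+\eta)F_\gamma .
$$
Hence $f(F)/F\to1$ as $F\to+\infty$. A concave datum gives the limit at $-\infty$. Being monotone, $f$ is finite.

Next let $U_0=\frac X2(x-\frac12)^2$ near $x=\frac12$, and put $F=\vp''(0)X/a(0)$. If $v>f(F^+)$ and $\eta$ is small, then $\psi=U_0+\eta(x-\frac12)^2+a(0)vt$ has $\mathcal J[\psi]$ fast near $(\frac12,0)$. By continuity, $U\le\psi$ on the parabolic boundary of a sufficiently short rectangle, and by (\ref{visc}) also inside it. The same argument works from below. Thus $U_t(\frac12,0^+)=a(0)f(F)$ whenever $f$ is continuous at $F$. The law of the medium is invariant under $y\mapsto-y$, so the limit motion from $-U_0$ is $-U$. This proves the symmetry. The last assertion now follows from (\ref{zero}).
\end{proof}

\begin{oss}[The pinning threshold]
By uniqueness in Theorem \ref{main}, a datum $U_0\in C^2$ is stationary in the critical regime if and only if
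$$
|U_0''|\le\overline\kappa(U_0')\quad\hbox{on }[0,1],\qquad\overline\kappa(p)=F_c\,\gamma^{-2/3}\,\frac{\bigl[16(1-p^2)(\vp(p)^2-p^2)\bigr]^{1/6}}{\vp''(p)} .
$$
In the periodic media of \cite{BGN,BS} the critical curvature is proportional to $\e/\tau$. Here it is proportional to $\e^{1/3}\tau^{-2/3}$, and its dependence on the slope and on the density of inclusions is explicit. For instance, $\overline\kappa(0)\sim\frac12F_c\gamma^{-2/3}q^{4/3}$ as $q\to0$. We do not know the value of $F_c$, or whether $f$ is continuous.
\end{oss}

\end{document}
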